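\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title{Parallel and Distributed Algorithms \\ for Spectral Sparsifiers of Optimal Size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a distributed algorithm that computes a $(1\pm\epsilon)$ spectral sparsifier with an optimal $O(n/\epsilon^2)$ expected number of edges. For polynomially bounded weights it uses messages of $O(\log n)$ bits and a polylogarithmic number of rounds, which depends neither on $\epsilon$ nor on the diameter. Earlier algorithms with such messages and no dependence on the diameter exceed the optimal size by a factor of more than $\log^2 n$. Our algorithm does not call a Laplacian solver. In the parallel model it extends to arbitrary weights and does $m\log^{O(1)}n$ work in polylogarithmic time for every $\epsilon$. Earlier nearly-linear time constructions of optimal size, including sequential ones, pay a further polynomial in $1/\epsilon$.
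\end{abstract}

\section{Introduction}

A spectral sparsifier of a graph $G$ with $n$ vertices and $m$ edges is a reweighted subgraph whose Laplacian quadratic form agrees with that of $G$ up to a factor of $1\pm\epsilon$. The notion is due to Spielman and Teng \cite{ST04}. Batson, Spielman and Srivastava \cite{BSS09} showed that $O(n/\epsilon^2)$ edges always suffice, and this cannot be improved \cite{CKST19}.

Koutis \cite{Koutis14} showed that a network can sparsify itself using short messages and without global coordination. His main theorem gives, for any sparsification factor $\rho$, a sparsifier of expected size $O(n\log^3 n\log^3\rho/\epsilon^2+m/\rho)$ in $O(\log^4 n\log^3\rho/\epsilon^2)$ rounds, along with a parallel implementation. It is natural to ask whether the logarithms in the size are the price of locality. We show that they can all be removed, and that the factor $1/\epsilon^2$ in the number of rounds can be removed with them.

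\textbf{Background on spectral sparsification.}
The fast algorithms fall into two families. The first relies on Laplacian solvers. Sampling by effective resistances gives $O(n\log n/\epsilon^2)$ edges \cite{SS08}. Lee and Sun \cite{LS17} reached the optimal size in time $m\epsilon^{-O(1)}\log^{O(1)}n$, and Jambulapati, Reis and Tian \cite{JRT24} lowered the dependence on $\epsilon$ to roughly $\epsilon^{-3.5}$. The best bound we know is due to Vaughn \cite{Vaughn26}, whose algorithm takes time $O(\epsilon^{-3}(m\log^2 n+n\log^3 n(\log\log n)^4))$. These methods are not local. Solving a Laplacian system in a network can take a number of rounds proportional to the diameter plus $\sqrt n$, up to logarithmic factors \cite{FGLPSY21}.

The second family is solver-free. It includes the algorithms of Kapralov and Panigrahy \cite{KP12} and of Koutis, which bound resistances by exhibiting many short paths. Kyng, Pachocki, Peng and Sachdeva \cite{KPPS17} refined Koutis's algorithm to $O(n\log^2 n\log\log n/\epsilon^2)$ edges, the smallest size we know in this family. Forster and de Vos \cite{FdV22} adapted it to broadcast communication. Baumann and Z\"ocklein \cite{BZ26} obtained $O(n\log^3 n/\epsilon^2)$ edges with parallel work and time independent of $\epsilon$. This family loses logarithms in two places: short paths overestimate resistances, and independent sampling needs an extra factor of $\log n$ even when the resistances are known exactly.

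\textbf{In this work.}
We avoid both losses. For polynomially bounded weights our algorithm returns a sparsifier of expected size
$$O(n/\epsilon^2+m/\rho)$$
in $O(\log^{13}n\log\rho)$ rounds with messages of $O(\log n)$ bits (Theorem~\ref{th:main}). The choice $\rho=n$ gives the optimal size. To our knowledge, even $O(n\log n/\epsilon^2)$ edges had not been achieved with such messages in $\mathrm{poly}(\log n,1/\epsilon)$ rounds. In the parallel model we get $O(n/\epsilon^2)$ edges for arbitrary weights, with $O(m\log^2 n+n\epsilon^{-2}\log^{16}n)$ work and polylogarithmic time (Theorem~\ref{th:pram}). This work is nearly linear in the sizes of the input and the output for all $\epsilon$. Our powers of $\log n$ are large, so for constant $\epsilon$ the algorithms of \cite{Koutis14,KPPS17,BZ26,Vaughn26} remain faster.

The algorithm repeatedly removes a constant fraction of the edges, in three steps. First, it tries to route a unit of flow between the endpoints of each edge by running a random walk for polylogarithmically many steps. An entropy argument shows that for most edges little demand is left unrouted. The crude bounds given by short paths are applied only to this leftover demand, where their logarithmic loss does no harm. Second, the edge weights perform a random walk of their own, in which an edge pauses whenever its flow comes close to a spectral barrier. This controls the error as measured by the local flows. Third, we show that the error which the local flows do not see is small automatically, by an inequality from free probability.

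Several ingredients come from earlier work. Short walks are used to estimate resistances in expanders in \cite{LiS23}. The walk on the weights follows the discrepancy approach of Reis and Rothvoss \cite{RR20}, and its potential function is that of Lee and Sun \cite{LS17}. A sequential process that skips dangerous edges, and moves the barrier in the direction of each inspected edge, appears in an existence proof of Vaughn \cite{Vaughn26}. The inequality from free probability is due to Bandeira, Boedihardjo and van Handel \cite{BBvH23}, and Bansal, Jiang and Meka \cite{BJM23} brought it into discrepancy theory. Our contributions are the certified local flows (Lemma~\ref{lem:flows}), a walk whose length is independent of $\epsilon$ and which needs no global information (Lemma~\ref{lem:walk}), and the proof that controlling the local flows is enough (Lemma~\ref{lem:transfer}).

\section{Background}

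\textbf{Models and conventions.}
The distributed model is CONGEST: in each synchronous round a vertex can send $O(\log n)$ bits to each neighbor in $G$. The vertices have distinct identifiers and know $n$, the parameters of the algorithm, a bound on the weights, and the weights of their own edges. The parallel model is the CRCW PRAM with unit-cost arithmetic, and its resource bounds hold with high probability. Input graphs are simple and $n$ is larger than a suitable constant.

We fix $\lambda=\lceil C_0\log n\rceil$ for a large constant $C_0$. A probability is \emph{negligible} if it is at most $\mathrm{poly}(n,\lambda)e^{-\Omega(\lambda)}$, and \emph{with high probability} means with all but negligible probability. By the choice of $C_0$, negligible probabilities are below any desired inverse polynomial in $n$. In particular, negligible events add $O(1)$ to an expected number of edges. Unmarked norms are Euclidean or spectral, and $\one_i$ is a standard basis vector.

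\textbf{Laplacians and resistances.}
For $G=(V,E,w)$ and $e=uv$ let $b_e=\one_u-\one_v$. The Laplacian is $L=L_G=\sum_e w_eb_eb_e^T$, and $G_1\preceq G_2$ means $L_{G_1}\preceq L_{G_2}$. We write $L^{+/2}$ for the square root of the pseudoinverse $L^+$. The effective resistance is $R_{u,v}=\|L^{+/2}(\one_u-\one_v)\|^2$. It is a metric on each component, it is the least energy $\sum_e f_e^2/w_e$ of a unit flow $f$ from $u$ to $v$, and $w_eR_e\le1$ for every edge.

\textbf{Spanners and decompositions.}
A path $p$ joining the endpoints of $e$ has stretch $w_e\sum_{e'\in p}1/w_{e'}$. A \emph{spanner} is a subgraph that contains a path of stretch at most $2\log n$ for every edge.

\begin{theorem}[\cite{BS07}]\label{th:spanner}
A spanner with $O(n\log n)$ edges in expectation can be computed in $O(\log^2 n)$ rounds, or with $O(m\log n)$ work in $O(\log^2 n)$ time.
\end{theorem}

\begin{theorem}[\cite{MPX13,FGdV21}]\label{th:ldd}
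Let $1/n\le\beta\le1/2$. The vertices of an unweighted graph can be randomly partitioned so that each part is spanned by a rooted tree of depth $O(\beta^{-1}\log n)$ in the graph, and each edge joins different parts with probability at most $\beta$. This takes $O(\beta^{-1}\log n)$ rounds, or $O(m+n)$ work and $O(\beta^{-1}\log^2 n)$ time.
\end{theorem}

To \emph{decompose} a graph is to apply Theorem~\ref{th:ldd} with $\beta=1/\lambda$, ignoring the weights. The trees then have depth at most $\lambda^2$.

\textbf{Random matrices.}
We use two known bounds. The first is from \cite{Tropp12}. The second is the consequence of Theorem 1.2 of \cite{BBvH23} that is stated immediately after it.

\begin{theorem}\label{th:matrix}
Let $Z_1,\dots,Z_k$ be real symmetric $d\times d$ matrices, and let
$$\sigma^2=\Big\|\sum_i Z_i^2\Big\|,\qquad v^2=\max_{M=M^T,\ \|M\|_F\le1}\ \sum_i(\tr MZ_i)^2.$$
\begin{itemize}
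\item[(a)] For independent uniform signs $\chi_i$ and $u>0$, $\Pr[\|\sum_i\chi_iZ_i\|\ge u]\le2d\,e^{-u^2/2\sigma^2}$.
\item[(b)] For independent standard Gaussians $g_i$, $\E\|\sum_i g_iZ_i\|=O(\sigma+v\log^{3/2}d)$.
\end{itemize}
\end{theorem}

\textbf{Norm tests.}
We estimate norms with stable sketches \cite{Indyk06}. Let $p\in\{1,2\}$. The \emph{$\ell_p$ test with threshold $\theta$} draws $\lambda$ fresh vectors $z$ with independent standard Cauchy ($p=1$) or Gaussian ($p=2$) entries. It computes each $z^Ty$ up to an additive error of $\theta/2$. The vector $y$ \emph{passes} if more than half of the results have absolute value at most $\theta$. The test \emph{errs} if $y$ passes although $\|y\|_p>4\theta$, or fails although $\|y\|_p<\theta/4$.

The product $z^Ty$ is distributed as $\|y\|_pz_1$, and both distributions satisfy $\Pr[|z_1|\le2]\ge0.7$ and $\Pr[|z_1|\le3/8]\le0.3$. By Hoeffding's inequality the test errs with negligible probability. By a union bound, the same vectors $z$ can serve for one test per edge.

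\textbf{Random walks.}
In any graph, lazy random walks started at the two ends of a typical edge soon have almost the same distribution. This is a finite form of an entropy argument used by Benjamini, Duminil-Copin, Kozma and Yadin \cite{BDKY15}. We include the proof.

\begin{lemma}\label{lem:entropy}
Let $H$ be a loopless weighted multigraph with at most $n$ vertices. Let $D$ be its diagonal matrix of weighted degrees $d_u$, and let $P=I-\frac12L_HD^+$. For every integer $t\ge1$,
$$\sum_e w_e\|P^tb_e\|_1^2\le\frac{8\ln n}{t}\sum_e w_e.$$
\end{lemma}
\begin{proof}
Isolated vertices can be ignored. The matrix $P$ is column-stochastic, so $p_u^s=P^s\one_u$ is a distribution, and
$$p_u^{s+1}=\sum_{e=uv}\frac{w_e}{2d_u}\,(p_u^s+p_v^s),$$
where the sum is over the edges at $u$. For any mixture $p=\sum_i\alpha_ip_i$, Pinsker's inequality gives
$$\Ent(p)-\sum_i\alpha_i\Ent(p_i)=\sum_i\alpha_i\,\mathrm{KL}(p_i\|p)\ge\frac12\sum_i\alpha_i\|p_i-p\|_1^2.$$
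Apply this to $p=p_u^{s+1}$ and use $\|p_u^s-p\|_1^2+\|p_v^s-p\|_1^2\ge\frac12\|P^sb_e\|_1^2$. Multiply by $d_u$ and sum over $u$. With $h_s=\sum_ud_u\Ent(p_u^s)$ we get
$$h_{s+1}-h_s\ge\frac14\sum_e w_e\|P^sb_e\|_1^2.$$
The right side does not increase with $s$. Since $h_0=0$ and $h_t\le2\ln n\sum_ew_e$, summing over $s<t$ proves the claim.
\end{proof}

\section{Parallel and Distributed Sparsification}

Sections~\ref{sec:flows} and~\ref{sec:sample} describe one phase of the algorithm. Its input is a graph $G$ with weights in $[1,\lambda^\lambda)$ and a parameter $\delta\in[e^{-\lambda},1]$. In the distributed model the weights have $O(\lambda^2)$ bits.

\subsection{Construction of Local Flows}\label{sec:flows}

We begin with crude bounds on the resistances. Koutis gets such bounds from a bundle of spanners computed one after another. Splitting the edges at random lets us compute all the spanners at once. The analysis uses the robust connectivities of \cite{KP12}, which serve the same purpose in \cite{BZ26}.

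\begin{lemma}\label{lem:crude}
We can compute a set $F\subseteq E$ with $\E|E\setminus F|=O(n/\delta^2)$ such that, with high probability, $w_eR_e\le4\delta^2\lambda^2$ for all $e\in F$. This takes $O(\lambda^4)$ rounds, or $O(m\lambda^2)$ work and $O(\lambda^3)$ time.
\end{lemma}
\begin{proof}
If $\delta^2\lambda\ge1$, take $F=E$. Otherwise let $k=\lceil1/(\delta^2\lambda)\rceil\le2/(\delta^2\lambda)$. A trial gives each edge one of $k$ colors, uniformly and independently, and computes a spanner of each color class. The classes are edge-disjoint, so they are processed simultaneously, each ignoring its isolated vertices. Run $\lambda$ independent trials, and let $F$ consist of the edges that are left out of the spanners in at least half of them. The costs follow from Theorem~\ref{th:spanner}, allowing $O(\lambda)$ messages per weight. An edge outside $F$ is in a spanner in more than half of the trials, so $\E|E\setminus F|=O(kn\log n)=O(n/\delta^2)$.

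Fix $e$. Call a color \emph{good} if its class contains a path that avoids $e$, joins the endpoints of $e$, and has stretch at most $\lambda$. Every color is good with the same probability $p_e$, independently of the color of $e$. If $e$ is left out, then its own color is good. So if $p_e<1/4$, Hoeffding's inequality gives $\Pr[e\in F]\le e^{-\lambda/8}$. If $p_e\ge1/4$, some coloring has at least $k/4$ good colors. Their paths are edge-disjoint, and splitting a unit flow evenly among them gives $w_eR_e\le4\lambda/k\le4\delta^2\lambda^2$.
\end{proof}

We next separate the scales of the weights. Let $F_j$ be the set of edges of $F$ with weight in $[\lambda^j,\lambda^{j+1})$, and let $F_{\ge j}=\bigcup_{i\ge j}F_i$. For each \emph{level} $j=0,\dots,\lambda-1$ do the following.
\begin{enumerate}
\item Decompose $(V,F_{\ge j})$. Call the parts \emph{clusters}.
\item Decompose the graph on $V$ formed by those edges of $F_{\ge j+28}$ that lie inside clusters. Call the parts \emph{cells}. Each cell is contained in a cluster.
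\item Let $H_j$ be the weighted multigraph whose vertices are the cells and whose edges are the edges of $F_j$ that lie inside clusters.
\end{enumerate}
Let $H$ be the disjoint union of the $H_j$, and let $E'\subseteq E$ be its edge set. An edge $e\in E'$ has an incidence vector $b_e$ in $G$ and an incidence vector $\bar b_e$ in $H$, with the same orientation. Loops of $H$ have $\bar b_e=0$ and do not count towards degrees. Let $B$ and $\bar B$ be the matrices with columns $b_e$ and $\bar b_e$ for $e\in E'$, let $W=\diag(w_e)_{e\in E'}$, and let $D$ be the matrix of weighted degrees of $H$. With $t=\lambda^{10}$ define
$$P=I-\tfrac12\bar BW\bar B^TD^+,\qquad N=\tfrac12W^{1/2}\bar B^TD^+\bar BW^{1/2},\qquad Q=I-(I-N)^t.$$
Since $\bar BW\bar B^T\preceq2D$, we have $0\preceq N\preceq I$ and $0\preceq Q\preceq I$. Up to scaling, the column $q_e=Q\one_e$ is the flow produced by $t$ steps of the walk on the demand $\bar b_e$.

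Finally, let $S$ be the set of $e\in E'$ for which $P^t\bar b_e$ passes the $\ell_1$ test with threshold $\lambda^{-4}$ and $q_e$ passes the $\ell_2$ test with threshold $\delta$. Only the edges of $S$ will be reweighted.

For the analysis, let $A=L^{+/2}BW^{1/2}$. Its columns are $a_e=\sqrt{w_e}L^{+/2}b_e$, and $AA^T\preceq I$. The algorithm never computes $A$.

\begin{lemma}\label{lem:flows}
The matrix $Q$ and the set $S$ satisfy the following.
\begin{itemize}
\item[(a)] $\E\rank Q\le30n$.
\item[(b)] $\E|E\setminus S|\le m/2+O(n/\delta^2)$.
\item[(c)] With high probability, every $e\in S$ has $\|q_e\|\le4\delta$ and $\|a_e-Aq_e\|\le16\delta\lambda^{-3/2}$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Fix $F$ and let $c_j$ be the number of components of $(V,F_{\ge j})$. Level $j$ has at least $c_j$ clusters, so $H_j$ has at least $c_j$ components. Fix a spanning forest of $(V,F_{\ge j+28})$. Each of its edges joins different cells of level $j$ with probability at most $2/\lambda$. So the expected number of these cells is at most $c_{j+28}+2n/\lambda$. Now $\rank Q=\rank\bar B$ is the number of vertices of $H$ minus its number of components. Hence
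$$\E\rank Q\le\sum_{j=0}^{\lambda-1}\big(c_{j+28}-c_j+2n/\lambda\big)\le30n.$$

(b) In expectation $O(n/\delta^2)$ edges lie outside $F$, and at most $m/\lambda\le m/4$ lie in $F\setminus E'$. Suppose no test errs. An edge that fails the $\ell_1$ test has $\|P^t\bar b_e\|_1^2\ge\lambda^{-8}/16$. The weights in $H_j$ differ by a factor of at most $\lambda$. By Lemma~\ref{lem:entropy}, the number of failing edges in $H_j$ is therefore at most
$$16\lambda^8\cdot\lambda\cdot\frac{8\ln n}{\lambda^{10}}\,|F_j|\le|F_j|/4.$$
Since $\sum_e\|q_e\|^2=\tr Q^2\le\rank Q$, at most $16\rank Q/\delta^2$ edges fail the $\ell_2$ test. Now use (a).

(c) Suppose no test errs and the bound of Lemma~\ref{lem:crude} holds. The first claim is then immediate. For the second, let $e\in S$ belong to level $j$ and define the flows $f_s=w_e^{-1/2}W^{1/2}(I-N)^s\one_e$. They satisfy
$$f_0=\one_e,\qquad f_{s+1}=f_s-\tfrac12W\bar B^TD^+\bar Bf_s,\qquad \bar Bf_s=P^s\bar b_e.$$
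We have $\|W\bar B^TD^+y\|_1\le\|y\|_1$ for all $y$, and $\|P^s\bar b_e\|_1\le2$. Thus $\|f_t\|_1\le t+1$. Let $\psi=Bf_t$ be the leftover demand in $G$. Then
$$a_e-Aq_e=A(I-N)^t\one_e=\sqrt{w_e}\,L^{+/2}\psi,\qquad\|\psi\|_1\le2(t+1)\le4\lambda^{10}.$$

The flows $f_s$ use only edges of $H_j$ inside the cluster containing $e$. So $\psi$ is supported on that cluster and its entries sum to zero. Its sum over a cell $C$ of level $j$ is $(P^t\bar b_e)_C$. Let $o$ be the root of the cluster and $o_C$ the root of $C$. Summing over the cells of the cluster, we get
\begin{equation}\label{eq:split}
\psi=\sum_C\sum_{u\in C}\psi_u(\one_u-\one_{o_C})+\sum_C(P^t\bar b_e)_C(\one_{o_C}-\one_o).
\end{equation}
A vertex $u\in C$ is joined to $o_C$ by at most $\lambda^2$ edges of $F_{\ge j+28}$, and $o_C$ is joined to $o$ by at most $\lambda^2$ edges of $F_{\ge j}$. Lemma~\ref{lem:crude}, the triangle inequality for resistances, and $w_e<\lambda^{j+1}$ give
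$$w_eR_{u,o_C}\le4\delta^2\lambda^{-23},\qquad w_eR_{o_C,o}\le4\delta^2\lambda^{5}.$$
Since $e$ passed the $\ell_1$ test, $\|P^t\bar b_e\|_1\le4\lambda^{-4}$. Applying $\sqrt{w_e}L^{+/2}$ to \eqref{eq:split} gives
$$\|a_e-Aq_e\|\le4\lambda^{10}\cdot2\delta\lambda^{-23/2}+4\lambda^{-4}\cdot2\delta\lambda^{5/2}=16\delta\lambda^{-3/2},$$
as claimed.
\end{proof}

\subsection{Sampling with a Local Barrier}\label{sec:sample}

Each edge $e\in S$ will change its weight to $(1+x_e)w_e$, where $x_e$ takes small random steps until it reaches $\pm1$. A second variable $y_e$ records the sum of the squared steps. Let $\eta=1/\lceil\lambda^{3/2}\rceil$ and $\mu=5122$. For the current $x,y\in\mathbb R^{E'}$ and each choice of sign, define
\begin{equation}\label{eq:Y}
Y_\pm=Q\diag\Big(\pm\frac x\delta-640\,y\Big)Q,\qquad
\tilde\Gamma_\pm=\frac1\mu\sum_{i=0}^{\mu\lambda-1}\Big(I-\frac{I-Y_\pm}{\mu}\Big)^i.
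\end{equation}
The aim is to keep $Y_\pm\prec I$. The matrix $\tilde\Gamma_\pm$ is a truncated series for $\Gamma_\pm=(I-Y_\pm)^{-1}$. None of these matrices is formed explicitly.

\begin{algorithm}[h]
\underline{Input:} Graph $G$, parameter $\delta$

\underline{Output:} Graph $\tilde G$
\begin{algorithmic}[1]
\STATE Compute $H$ and $S$ as in Section~\ref{sec:flows}, and set $x_e:=y_e:=0$ for all edges
\FOR{$4/\eta^2$ iterations}
\STATE Call $e\in S$ \emph{blocked} if $\tilde\Gamma_+q_e$ or $\tilde\Gamma_-q_e$ fails the $\ell_2$ test with threshold $\delta$
\STATE Each unblocked $e\in S$ with $|x_e|<1$ \emph{moves}: it draws a fresh uniform sign $\chi_e$ and sets $x_e:=x_e+\eta\chi_e$ and $y_e:=y_e+\eta^2$
\ENDFOR
\STATE Return the graph with weights $(1+x_e)w_e$, without its edges of weight zero
\end{algorithmic}
\caption{\textsc{LocalSample}}
\end{algorithm}

Since $1/\eta$ is an integer, we always have $|x_e|\le1$. Also $0\le y_e\le4$. We first analyze a single move.

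\begin{lemma}\label{lem:step}
Let $Y\prec I$ be symmetric and let $\Gamma=(I-Y)^{-1}$. Suppose $\|h\|\le4$, $\|\Gamma h\|\le16$ and $0<\xi\le1/640$. For a uniform sign $\chi$ let $Y'=Y+(\chi\xi-640\xi^2)hh^T$. Then $Y'\prec I$ and
$$\E\tr e^{(I-Y')^{-1}}\le\tr e^{\Gamma}.$$
\end{lemma}
\begin{proof}
Assume $h\ne0$. Let $\kappa=\chi\xi-640\xi^2$, $z=\Gamma h$, $\alpha=h^Tz\le64$ and $\beta=\|z\|^2\le256$. Then $|\kappa|\le2\xi$ and $\alpha|\kappa|<1/2$, so $Y'\prec I$. By the Sherman--Morrison formula, $(I-Y')^{-1}=\Gamma+szz^T$, where
$$s=\frac{\kappa}{1-\alpha\kappa}\le\kappa+2\alpha\kappa^2\le\chi\xi-128\xi^2.$$
The Golden--Thompson inequality gives
$$\tr e^{\Gamma+szz^T}\le\tr\big(e^\Gamma e^{szz^T}\big)=\tr e^\Gamma+\frac{e^{s\beta}-1}{\beta}\,z^Te^\Gamma z.$$
Finally, $\E e^{s\beta}\le\cosh(\beta\xi)\,e^{-128\beta\xi^2}\le e^{\beta\xi^2(\beta/2-128)}\le1$.
\end{proof}

In the next two lemmas we condition on $Q$ and $S$, and assume that they satisfy the bounds of Lemma~\ref{lem:flows}(c). We write $r=\rank Q$.

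\begin{lemma}\label{lem:walk}
With high probability the final $x$ satisfies $\|Q\diag(x)Q\|\le2561\,\delta$. The expected number of $e\in S$ with $x_e\ne-1$ at the end is at most $\frac34|S|+O(r/\delta^2+1)$.
\end{lemma}
\begin{proof}
The range of $Q$ contains every $q_e$ and is invariant under $Y_\pm$. We restrict all operators to this space. The potential $\Phi=\tr e^{\Gamma_+}+\tr e^{\Gamma_-}$ then starts at $2er$. For the analysis, perform the moves of an iteration one at a time in a fixed order. \emph{Stop} as soon as one of the following happens:
\begin{itemize}
\item[(i)] a test errs;
\item[(ii)] $Y_+$ or $Y_-$ differs by more than $1/(2\lambda)$ in norm from its value at the start of the iteration;
\item[(iii)] $\Phi>e^\lambda$.
\end{itemize}
We show by induction that Lemma~\ref{lem:step} applies to every move up to the stop, so that $Y_\pm\prec I$ throughout.

Consider the start of an iteration, before the stop. Since $\Phi\le e^\lambda$, we have $\|\Gamma_\pm\|\le\lambda$. Also $I-Y_\pm=I+Y_\mp+1280\,Q\diag(y)Q$. Hence
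\begin{equation}\label{eq:spectrum}
\lambda^{-1}I\preceq I-Y_\pm\preceq\mu I.
\end{equation}
Summing the series in \eqref{eq:Y} gives $\tilde\Gamma_\pm=\big(I-(I-(I-Y_\pm)/\mu)^{\mu\lambda}\big)\Gamma_\pm$. By \eqref{eq:spectrum}, the first factor has eigenvalues in $[1-1/e,1]$. So, if no test errs, an unblocked edge has $\|\Gamma_\pm q_e\|\le8\delta$ for both signs, and a blocked edge has $\|\Gamma_\pm q_e\|\ge\delta/4$ for at least one sign.

When the turn of a moving edge $e$ comes, $Y_\pm$ has changed by some $\Delta$ with $\|\Delta\|\le1/(2\lambda)$. The current inverse is $(I-\Gamma_\pm\Delta)^{-1}\Gamma_\pm$, and it maps $q_e$ to a vector of norm at most $16\delta$. The move adds $(\pm\chi_e\xi-640\xi^2)hh^T$ to $Y_\pm$, where $h=q_e/\delta$ and $\xi=\eta\delta$. So Lemma~\ref{lem:step} applies. It follows that $\Phi$, frozen at the stop, is a nonnegative supermartingale.

We next show that a stop has negligible probability. For (i) this is the guarantee of the tests. For (iii), the maximal inequality for nonnegative supermartingales gives the bound $2er\cdot e^{-\lambda}$. For (ii), the moving edges of an iteration are determined before their signs are drawn. Any prefix of them changes $Y_\pm$ by
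$$\pm\frac\eta\delta\sum_e\chi_eq_eq_e^T-640\eta^2\sum_eq_eq_e^T.$$
Since $\sum_eq_eq_e^T\preceq Q^2\preceq I$, the second term has norm at most $640\eta^2\le1/(4\lambda)$. The first term has $\sigma^2\le16\eta^2\le16\lambda^{-3}$. By Theorem~\ref{th:matrix}(a), its norm exceeds $1/(4\lambda)$ with probability at most $2re^{-\lambda/512}$. A union bound over prefixes and iterations handles (ii).

If there is no stop, then at the end
$$\pm\delta^{-1}Q\diag(x)Q=Y_\pm+640\,Q\diag(y)Q\preceq2561\,I,$$
which is the first claim.

For the second claim, note that $\sum_e\|\Gamma_\pm q_e\|^2\le\tr\Gamma_\pm^2\le\tr e^{\Gamma_\pm}$. So before the stop an iteration blocks at most $16\Phi/\delta^2$ edges. Since the frozen potential has expectation at most $2er$, each iteration blocks $O(r/\delta^2+1)$ edges in expectation. Each $x_e$ is a martingale, so the expected total number of moves is $\E\|x\|^2/\eta^2\le|S|/\eta^2$. An edge of $S$ that ends with $|x_e|<1$ has moved or been blocked in each of the $4/\eta^2$ iterations. The expected number of such edges is therefore at most $|S|/4+O(r/\delta^2+1)$. Finally, $1+x_e$ is nonnegative with mean one, so $\Pr[x_e=1]\le1/2$.
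\end{proof}

The barrier controls the vectors $Aq_e$, whereas the true error is expressed by the vectors $a_e$. Bounding the difference as in Theorem~\ref{th:matrix}(a) would cost a factor of $\sqrt{\log n}$ in the error, and thus $\log n$ in the size. Part (b) avoids this loss, because the closeness of $a_e$ and $Aq_e$ makes the parameter $v$ small.

\begin{lemma}\label{lem:transfer}
Let $\hat a_e=Aq_e$ and $Z_e=a_ea_e^T-\hat a_e\hat a_e^T$. With high probability the final $x$ satisfies $\|\sum_{e\in S}x_eZ_e\|=O(\delta)$, with an absolute constant.
\end{lemma}
\begin{proof}
We first remove the adaptivity. We claim that for every convex $\Psi:\mathbb R^S\to[0,\infty)$ and a standard Gaussian vector $g$,
\begin{equation}\label{eq:convex}
\E\Psi(x)\le\E\Psi(\sqrt{2\pi}\,g).
\end{equation}
Take an independent standard Gaussian vector $g^s$ for each iteration $s$, and let the moving edges use the signs of their coordinates in $g^s$. Let $\gamma=\eta\sqrt{\pi/2}$, and let $x^s$ be the state after iteration $s$. Condition on the history up to and including the tests of iteration $s$, on the signs used in that iteration, and on all $g^i$ with $i>s$. The conditional expectation of $\gamma g^s$ is then $x^s-x^{s-1}$. By Jensen's inequality,
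$$\E\Psi\Big(x^s+\gamma\sum_{i>s}g^i\Big)\le\E\Psi\Big(x^{s-1}+\gamma\sum_{i\ge s}g^i\Big).$$
Chaining these inequalities gives \eqref{eq:convex}, since $\gamma^2\cdot4/\eta^2=2\pi$.

We now bound the parameters of $X=\sum_{e\in S}g_eZ_e$. Let $\ell_e=a_e-\hat a_e$. We have $\|\hat a_e\|\le4\delta$ and $\|\ell_e\|\le16\delta\lambda^{-3/2}$, so $\|a_e\|\le5\delta$. Both $\sum_ea_ea_e^T$ and $\sum_e\hat a_e\hat a_e^T$ are at most $I$. From $Z_e^2\preceq2\|a_e\|^2a_ea_e^T+2\|\hat a_e\|^2\hat a_e\hat a_e^T$ we get $\sigma^2\le82\delta^2$. For symmetric $M$ with $\|M\|_F\le1$ we have $\tr MZ_e=\ell_e^TM(a_e+\hat a_e)$, and so
$$\sum_{e\in S}(\tr MZ_e)^2\le\max_{e\in S}\|\ell_e\|^2\cdot\|MA(I+Q)\|_F^2\le4\max_{e\in S}\|\ell_e\|^2.$$
Thus $v\le32\delta\lambda^{-3/2}$, and Theorem~\ref{th:matrix}(b) gives $\E\|X\|=O(\delta)$.

By the definition of $v$, the map $g\mapsto X$ is $v$-Lipschitz into the Frobenius norm, so $\|X\|$ is a $v$-Lipschitz function of $g$. Gaussian concentration gives $\E e^{s\|X\|}\le\exp(s\,\E\|X\|+s^2v^2/2)$ for $s\ge0$. Take $s=\sqrt{2\pi}\lambda/\delta$ and apply \eqref{eq:convex} to get
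$$\E\exp\Big(\frac\lambda\delta\Big\|\sum_ex_eZ_e\Big\|\Big)\le e^{C\lambda}$$
for an absolute constant $C$. By Markov's inequality, the norm exceeds $(C+1)\delta$ with probability at most $e^{-\lambda}$.
\end{proof}

We can now state the guarantees of one phase.

\begin{theorem}\label{th:sample}
There is an absolute constant $C_1\ge1$ such that the output $\tilde G$ of \textsc{LocalSample} has the following properties.
\begin{itemize}
\item[(a)] With high probability, $(1-C_1\delta)G\preceq\tilde G\preceq(1+C_1\delta)G$.
\item[(b)] Its expected number of edges is at most $\frac78m+O(n/\delta^2)$.
\end{itemize}
The algorithm takes $O(\log^{13}n)$ rounds, or $O((m+n)\log^{11}n)$ work and $O(\log^{11}n)$ time.
\end{theorem}
\begin{proof}
For (a), the matrix $L_{\tilde G}-L$ vanishes on the kernel of $L$, and
$$L^{+/2}(L_{\tilde G}-L)L^{+/2}=\sum_{e\in S}x_ea_ea_e^T=AQ\diag(x)QA^T+\sum_{e\in S}x_eZ_e.$$
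Both terms have norm $O(\delta)$ by Lemmas~\ref{lem:walk} and~\ref{lem:transfer}. For (b), Lemma~\ref{lem:walk} bounds the expected size by $m-\frac14\E|S|+O(\E r/\delta^2+1)$, and we apply parts (a) and (b) of Lemma~\ref{lem:flows}.

\emph{Implementation.} Computing $F$ and the $2\lambda$ decompositions is well within the stated bounds. It remains to implement the tests. Their basic operation is to multiply $\lambda$ vectors by $N$ or by $P^T$. A coordinate indexed by an edge is held by its endpoints, and a coordinate indexed by a cell is held by all vertices of the cell. The random choices of an edge are made by its endpoint with the smaller identifier, and those of a cell by its root. For each vector, a basic operation needs one sum and one broadcast in each cell, and one exchange over each edge. The degrees $D$ are computed in the same way. The trees of the cells of one level are disjoint and have depth at most $\lambda^2$. Pipelining the $\lambda$ vectors thus takes $O(\lambda^2)$ rounds per level, and $O(\lambda^3)$ rounds in all. On the PRAM we build $H$ explicitly, omitting cells that meet no edge. A basic operation then takes $O(m\lambda)$ work and $O(\lambda)$ time.

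The $\ell_1$ tests need the values $\bar b_e^T(P^T)^tz$, which take $\lambda^{10}$ basic operations for all edges together. The $\ell_2$ tests need the entries of $Qz$ and of $Q\tilde\Gamma_\pm z$. By \eqref{eq:Y}, this takes $O(\lambda)$ multiplications by $Q$ per iteration, and $O(\lambda^4)$ in total. To multiply by $Q$ we use the Chebyshev expansion $u^t=\sum_{i=0}^t\pi_iT_i(u)$, where $\pi_i$ is the probability that a sum of $t$ uniform signs has absolute value $i$ (see \cite{SV14}). By Hoeffding's inequality, dropping the terms with $i>\lambda^6$ changes the value on $[-1,1]$ by at most $2e^{-\lambda^2/2}$. We evaluate the remaining terms at $I-N$ by the three-term recurrence. Altogether there are $O(\lambda^{10})$ basic operations, which gives the stated costs.

\emph{Precision.} The variables $x,y$ are exact. Rounding affects only the tests, which tolerate an additive error of $e^{-\lambda}/2$. The matrices $N$ and $P$ do not change if the weights of level $j$ are divided by $\lambda^j$, so we may compute with weights in $[1,\lambda)$. With high probability all entries of the vectors $z$ are at most $e^\lambda$ in absolute value. An error made at any step is amplified by at most $e^{O(\lambda)}$ in the rest of a test. Indeed, $P^T$ is a contraction in $\ell_\infty$, the Chebyshev recurrence amplifies an error by at most its degree plus one, and the diagonal matrix in \eqref{eq:Y} has norm $O(1/\delta)$. Moreover, until the stop in Lemma~\ref{lem:walk}, $I-(I-Y_\pm)/\mu$ is a contraction by \eqref{eq:spectrum}, which also holds on the kernel of $Q$. So the truncation is harmless and numbers of $O(\lambda)$ bits suffice. Numbers that overflow after a negligible event are clipped.
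\end{proof}

\subsection{The Algorithm}

The main routine runs the phases with geometrically increasing values of $\delta$. Both the error and the additive terms in the size are then dominated by the last phases.

\begin{algorithm}[h]
\underline{Input:} Graph $G$, parameters $\epsilon,\rho$

\underline{Output:} Graph $\tilde G$
\begin{algorithmic}[1]
\STATE If $\epsilon\le n^{-1/2}$, return $G$
\STATE Set $G_0:=G$ and $J:=\lceil\log_{8/7}\rho\rceil$
\FOR{$i=1,\dots,J$}
\STATE Set $\delta_i:=0.95^{J-i}\epsilon/(40C_1)$ and $G_i:=\eta^{i}\cdot\textsc{LocalSample}(\eta^{-i}G_{i-1},\delta_i)$
\ENDFOR
\STATE Return $G_J$
\end{algorithmic}
\caption{\textsc{LocalSparsify}}
\end{algorithm}

\begin{theorem}\label{th:main}
Let $G$ have weights in $[1,n^{O(1)}]$, given with $O(\log n)$ bits in the distributed model. Let $0<\epsilon\le1$ and $2\le\rho\le n$. \textsc{LocalSparsify} returns a reweighted subgraph $\tilde G$ with
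$$O(n/\epsilon^2+m/\rho)$$
edges in expectation, and with high probability
$$(1-\epsilon)G\preceq\tilde G\preceq(1+\epsilon)G.$$
It takes $O(\log^{13}n\log\rho)$ rounds in the CONGEST model. On the CRCW PRAM it does $O((m+n)\log^{11}n\log\rho)$ work in $O(\log^{11}n\log\rho)$ time.
\end{theorem}
\begin{proof}
If $\epsilon\le n^{-1/2}$, then $m\le n/\epsilon^2$ and there is nothing to prove. Otherwise we first check that the calls are valid. We have $J=O(\log n)$ with a constant independent of $C_0$, so $e^{-\lambda}\le\delta_i\le1$. A phase multiplies each surviving weight by a multiple of $\eta$ in $[\eta,2]$. Hence the weights of $\eta^{-i}G_{i-1}$ are integer multiples of the original weights, and they lie in $[1,\lambda^{2J}n^{O(1)}]\subseteq[1,\lambda^\lambda)$.

Since $\sum_iC_1\delta_i\le\epsilon/2$, we have $\prod_i(1-C_1\delta_i)\ge1-\epsilon$ and $\prod_i(1+C_1\delta_i)\le e^{\epsilon/2}\le1+\epsilon$. Theorem~\ref{th:sample}(a) and a union bound give the spectral guarantee. By Theorem~\ref{th:sample}(b), the expected size of $G_J$ is at most
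$$\Big(\frac78\Big)^Jm+\sum_{i=1}^J\Big(\frac78\Big)^{J-i}O\Big(\frac n{\delta_i^2}\Big)
\le\frac m\rho+O\Big(\frac n{\epsilon^2}\Big)\sum_{k\ge0}\Big(\frac{0.875}{0.9025}\Big)^k=\frac m\rho+O\Big(\frac n{\epsilon^2}\Big).$$
The costs are $J$ times those of Theorem~\ref{th:sample}.
\end{proof}

\section{Parallel Sparsification with Arbitrary Weights}

\textbf{The reduction.}
On the PRAM we can remove the restriction on the weights by contracting much heavier edges, a standard device in sparsification \cite{BK96,ST04}. We also lower the work on dense graphs by first running the algorithm of Baumann and Z\"ocklein \cite{BZ26}. For weights in $[1,n^{O(1)}]$ and $\epsilon>n^{-1/2}$, it returns with high probability a $(1\pm\epsilon)$ sparsifier with $O(n\log^3n/\epsilon^2)$ edges, using $O(m\log^2n)$ work and $O(\log^2n\log^*n)$ time. It only increases the weights of the edges it keeps, so the weights of the sparsifier are again in $[1,n^{O(1)}]$.

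\begin{theorem}\label{th:pram}
Let $G$ have arbitrary positive weights and let $0<\epsilon\le1$. With high probability, a $(1\pm\epsilon)$ spectral sparsifier of $G$ with $O(n/\epsilon^2)$ edges can be computed in $O(\log^{12}n)$ time with
$$O\big(m\log^2n+\min\{m,\,n/\epsilon^2\}\log^{16}n\big)$$
work.
\end{theorem}
\begin{proof}
We may assume $m\ge Cn/\epsilon^2$ for a large constant $C$, since otherwise we return $G$. Then $\epsilon\ge\sqrt{C/n}$. Let $K=n^{10}$. For an integer $i$, let $E_i$ be the set of edges with weight in $[K^i,K^{i+1})$, and let $c_i$ be the number of components of $(V,E_{\ge i})$. For each nonempty $E_i$, form $\bar G_i$ from $(V,E_i)$ by identifying the vertices in each component of $(V,E_{\ge i+2})$. Discard loops and isolated vertices, and move the weight of each family of parallel edges onto one of its members.

A spanning forest of $\bar G_i$ has at most $c_{i+2}-c_i$ edges, so $\bar G_i$ has at most $2(c_{i+2}-c_i)$ vertices. Hence the disjoint union $\bar G$ of the graphs $K^{-i}\bar G_i$ has at most $4n$ vertices, and its weights lie in $[1,n^{12}]$. Pad it to $4n$ vertices.

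To build $\bar G$, each edge of $E_i$ asks for the components of its endpoints at threshold $i+2$. Compute the components at the median of the distinct thresholds, and answer the queries there. Recurse on the higher queries with the edges above the median. In parallel, recurse on the lower queries with the other edges, after contracting these components. There are $O(\log n)$ levels, and each edge or query belongs to at most one subproblem per level. With sorting and parallel connectivity \cite{SV82}, this takes $O(m\log^2n)$ work and $O(\log^2n)$ time.

Apply the algorithm of \cite{BZ26} to $\bar G$ with accuracy $\epsilon/5$. On the result, run $\lambda$ independent copies of \textsc{LocalSparsify} with accuracy $\epsilon/5$ and $\rho=\log^3n$, and keep the sparsest output. By Markov's inequality each copy has $O(n/\epsilon^2)$ edges with probability at least $1/2$. So with high probability we get a $(1\pm\epsilon/2)$ sparsifier of $\bar G$ of this size, within the stated costs. It restricts to a sparsifier of each part of the disjoint union. Undoing the scaling gives weights $\tilde w$ on $E$, which we return.

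It remains to bound the error due to contraction. Fix $z\in\mathbb R^V$. Let $z^i$ assign to each vertex the value of $z$ at a fixed representative of its component in $(V,E_{\ge i+2})$. For $\omega\in\{w,\tilde w\}$ let
$$\mathcal E(\omega)=\sum_e\omega_e(b_e^Tz)^2,\qquad\bar{\mathcal E}(\omega)=\sum_i\sum_{e\in E_i}\omega_e(b_e^Tz^i)^2.$$
We know that $|\bar{\mathcal E}(\tilde w)-\bar{\mathcal E}(w)|\le\frac\epsilon2\bar{\mathcal E}(w)$. Cauchy--Schwarz along a path in $E_{\ge i+2}$ gives $(z_u-z^i_u)^2\le nK^{-i-2}\mathcal E(w)$ for every vertex $u$. Also $\sum_{e\in E_i}\omega_e\le2|E_i|K^{i+1}$; for $\tilde w$ this follows by taking traces in the guarantee for $\bar G_i$. By the triangle inequality,
$$\Big(\sqrt{\mathcal E(\omega)}-\sqrt{\bar{\mathcal E}(\omega)}\Big)^2\le\sum_i2|E_i|K^{i+1}\cdot4nK^{-i-2}\mathcal E(w)\le8n^{-7}\mathcal E(w).$$
Therefore $|\mathcal E(\tilde w)-\mathcal E(w)|\le(\epsilon/2+O(n^{-7/2}))\,\mathcal E(w)\le\epsilon\,\mathcal E(w)$.
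\end{proof}

\section{Concluding Remarks}

\textbf{Remark 1.} The size in Theorem~\ref{th:main} is optimal, but the constants and the powers of $\log n$ are far from practical. The largest cost comes from the walk length $t=\lambda^{10}$. It would be interesting to reach the optimal size in a number of rounds close to that needed for a single spanner. We claim no improvement for solving SDD linear systems, which is the application in \cite{Koutis14}.

\textbf{Remark 2.} Lemma~\ref{lem:flows} may be useful by itself. It locally certifies $w_eR_e=\|a_e\|^2\le25\delta^2$ for all but $m/2+O(n/\delta^2)$ edges in expectation. A bundle of spanners that certifies the same bound as in \cite{Koutis14} sets aside $O(n\log^2n/\delta^2)$ edges.

\textbf{Remark 3.} Our distributed algorithm assumes polynomially bounded weights, as is usual when messages have $O(\log n)$ bits. The theorem in \cite{Koutis14} is stated without this assumption. The reduction of Section~4 computes connected components and so is not local. We do not know how to obtain Theorem~\ref{th:main} in the distributed model for an unbounded range of weights, or how to make the algorithm deterministic.

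\end{document}
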